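\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\title[Minimizing integro-differential harmonic maps]{Minimizing integro-differential harmonic maps between spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Mob}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\aleq}{\precsim}
\newcommand{\ageq}{\succsim}

\begin{document}

\begin{abstract}
For $s\in(0,1)$ we minimize the conformally invariant energy
\[
\int_{\S^n}\int_{\S^n}\frac{|u(x)-u(y)|^{n/s}}{|x-y|^{2n}}\,dx\,dy
\]
among maps $u:\S^n\to\S^n$ of prescribed degree. In every dimension $n$, and for all $s\ge\frac{n}{2n+4}$, we show that the M\"obius transformations are the only maps of least energy among those of nonzero degree. For $n/s>2$ we also prove a stability estimate. On the circle we show that a minimizer of degree one exists for every $s\in(0,1)$, which answers a question of Mironescu and of Brezis and Mironescu. For $s\ge\frac14$ we find the minimizers on the circle in all degrees: they are the Blaschke products and their conjugates.
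\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge1$, $s\in(0,1)$ and $p=\frac ns$. We give the unit sphere $\S^n\subset\R^{n+1}$ its normalized surface measure and consider
\begin{equation}\label{eq:energy}
E_p(u):=\int_{\S^n}\int_{\S^n}\frac{|u(x)-u(y)|^{p}}{|x-y|^{2n}}\,dx\,dy,\qquad u:\S^n\to\S^n .
\end{equation}
After a stereographic projection, the critical points of \eqref{eq:energy} are the integro-differential harmonic maps of Schikorra \cite{S}. He proved that they are H\"older continuous, and he named the construction of minimizers in a given homotopy class as a next goal. That problem is our subject.

Maps of finite energy have a degree \cite{BN1}, and Bourgain, Brezis and Mironescu \cite{BBM} proved that
\begin{equation}\label{eq:BBM}
|\deg u|\le C(n,p)\,E_p(u).
\end{equation}
So for $d\neq0$ the numbers
\[
m_p(d):=\inf\{E_p(u):\ u\in W^{s,p}(\S^n,\S^n),\ \deg u=d\}
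\]
are positive. Since $E_p$ is invariant under the noncompact M\"obius group $\Mob$ of $\S^n$, minimizing sequences can lose their degree in the limit. Whether $m_p(1)$ is attained was asked for $n=1$ by Mironescu \cite{Mi} and by Brezis and Mironescu \cite{BM}.

For $n=1$ and $p=2$ the energy is diagonal in Fourier variables, and the minimizers are the Blaschke products and their conjugates; see \cite{BMRS}. Mazowiecka and Schikorra \cite{MS1} showed for general $n$ and $s$ that the degrees which admit a minimizer generate $\Z$. This does not say which degrees they are. On the circle, a minimizer of degree one was obtained for $s$ near $\frac12$ in \cite{Mi,MS2}. Recently Martino, Mazowiecka and Schikorra \cite{MMS} proved that the identity of $\S^1$ is a minimizer for $s$ in a small neighbourhood of $\frac12$, and that it is not one for $s<\frac18$. These results near $s=\frac12$ perturb the Hilbert space case. For $n\ge2$ we know of no $s\in(0,1)$ for which the minimizers had been identified.

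Our main result holds in all dimensions and is not perturbative.

\begin{theorem}\label{th:main}
Let $n\ge1$ and $\frac{n}{2n+4}\le s<1$, that is, $n<p\le 2n+4$. Every $u\in W^{s,p}(\S^n,\S^n)$ with $\deg u\ne0$ satisfies
\begin{equation}\label{eq:sharp}
E_p(u)\ \ge\ E_p(\id)=\frac{2^{p-2n}\,\Gamma(n)\,\Gamma(\frac{p-n}{2})}{\Gamma(\frac n2)\,\Gamma(\frac p2)},
\end{equation}
with equality if and only if $u\in\Mob$. If $p>2$, there is moreover $c=c(n,p)>0$ such that
\begin{equation}\label{eq:stab}
E_p(u)-E_p(\id)\ \ge\ c\inf_{\phi\in\Mob}E_p(u-\phi).
\end{equation}
\end{theorem}

The range contains all $s\ge\frac12$. In particular it contains $p=n+1$, the trace space of the conformally invariant $(n+1)$-energy on the ball. For $n\ge2$ the condition $p>2$ always holds. The estimate \eqref{eq:stab} is a nonlocal counterpart of the stability theorem of Guerra, Lamy and Zemas \cite{GLZ} for the $n$-energy.

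Some restriction on $s$ is needed. For $n=1$ this is shown in \cite{MMS}, and it is true in every dimension.

\begin{proposition}\label{pr:notmin}
For every $n\ge1$ we have $m_p(1)<E_p(\id)$ if $p$ is large enough.
\end{proposition}

On the circle we can nevertheless settle the existence question in degree one for all $s$.

\begin{theorem}\label{th:existence}
Let $n=1$. For every $s\in(0,1)$ the infimum $m_p(1)$ is attained. For $s\le\frac16$ we have
\begin{equation}\label{eq:twosided}
\tfrac29\,3^{p/2}\ \le\ m_p(1)\ <\ \tfrac5{12}\,3^{p/2}.
\end{equation}
\end{theorem}

These minimizers are H\"older continuous by \cite{S,MS1}. They are M\"obius maps for $s\ge\frac16$, and by \cite{MMS} they are not for $s<\frac18$. Finally, we determine the best constant in \eqref{eq:BBM} on the circle when $s\ge\frac14$.

\begin{theorem}\label{th:alldegrees}
Let $n=1$ and $\frac14\le s<1$. Every $u\in W^{s,p}(\S^1,\S^1)$ satisfies
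\[
E_p(u)\ \ge\ |\deg u|\,E_p(\id).
\]
If $d=\deg u\neq0$, equality holds if and only if $u$ or $\bar u$ is a Blaschke product of degree $|d|$.
\end{theorem}

Several ideas in the proofs come from other problems. Fixing the M\"obius gauge by a centre of mass condition is Hersch's device \cite{H}, see also Li and Yau \cite{LY}. Frank and Lieb \cite{FL} combined it with the Funk--Hecke formula to prove the sharp Hardy--Littlewood--Sobolev inequality. A convexity inequality followed by a spectral gap is how Abrams, Cantarella, Fu, Ghomi and Howard \cite{ACFGH} showed that circles minimize O'Hara's knot energies. Lemma~\ref{la:target} is a variant for balanced measures of Bj\"orck's results \cite{Bj} on distance integrals. The multiplicative splitting in Section~\ref{s:existence} is in the spirit of \cite{Mi}. The number $\sqrt3$ behind \eqref{eq:twosided} is the threshold that Nguyen \cite{Ng} found in a related estimate for the degree.

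Three questions remain open here. We do not find the exact value of $s$ at which the identity stops being minimal; on the circle the undecided range is $\frac18\le s<\frac16$. For $n\ge2$ we do not prove existence when $s<\frac n{2n+4}$. And we compute $m_p(d)$ for $|d|\ge2$ only in the range of Theorem~\ref{th:alldegrees}.

Section~\ref{s:sketch} outlines the arguments and Section~\ref{s:notation} fixes notation. Theorem~\ref{th:main} is derived in Section~\ref{s:main} from Lemma~\ref{la:main}, which rests on the two estimates of Section~\ref{s:balanced}. Sections~\ref{s:circle} and~\ref{s:existence} prove Theorems~\ref{th:alldegrees} and~\ref{th:existence}. The appendices contain a spherical integral and the proof of Proposition~\ref{pr:notmin}.

\section{Sketch of the proof}\label{s:sketch}

Throughout the paper we abbreviate
\[
X:=|x-y|^2,\qquad Y:=|u(x)-u(y)|^2,\qquad q:=\frac p2,\qquad a:=q-n .
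\]
Call $u$ \emph{balanced} if $\int u=0$. A map of nonzero degree can be balanced by a M\"obius transformation of the domain. This is the only use of the degree when $p>2$ in Theorem~\ref{th:main}. For a balanced map, $\iint Y=2=\iint X$. When $n=1$ and $p=4$ this already gives \eqref{eq:sharp}, by the Cauchy--Schwarz inequality:
\[
E_4(u)=\iint\frac{Y^2}{X}\ \ge\ \frac{(\iint Y)^2}{\iint X}=2=E_4(\id).
\]
In general we write
\[
E_p(u)=\iint\Big(\frac YX\Big)^{q}X^a .
\]
The quotient $Y/X$ is constant for the identity. So convexity lets us lower the exponent $q$ to any $r\in[1,q)$ with no loss at the identity, and it remains to show
\begin{equation}\label{eq:goal}
\iint Y^rX^{a-r}\ \ge\ \iint X^a .
\end{equation}
Two choices of $r$ make the left-hand side computable.

If $r=1$, it is a quadratic form in $u$, which the spherical harmonics of the \emph{domain} diagonalize. For $a\le1$ its lowest eigenvalue on functions of mean zero belongs to the linear functions.

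If $r=a$, the points $x$ and $y$ drop out. The left-hand side is then a quadratic form in the distribution of $u$, which the spherical harmonics of the \emph{target} diagonalize. For $1\le a\le2$ its only negative eigenvalue belongs to the centre of mass, and that vanishes. The two cases together cover $p\le2n+4$.

On the circle with $p\ge6$, a similar argument gives every balanced map an energy of at least $\frac29\,3^{p/2}$. A balanced minimizing sequence that loses its degree splits into two parts, and each pays this amount. We exclude this with an explicit map of degree one which costs less than twice as much. It stays near the vertices of an equilateral triangle on most of the circle.

Theorem~\ref{th:alldegrees} needs a bound that is additive in the degree. There we expand $E_p(u)$ in the energies $E_2(u^k)$ and compare these through Hankel operators.

\section{Preliminaries and Notation}\label{s:notation}

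We write $\iint$ for integration over $\S^n\times\S^n$ and $\|\cdot\|$ for the norm of $L^2(\S^n)$. The symbols $\aleq$ and $\ageq$ hide positive constants that depend only on $n$ and $p$. We use \eqref{eq:energy} also for maps into $\R^{n+1}$. Since $p>n$, we have $a>-\frac n2$, so $X^a$ is integrable.

\subsection{Degree}
We use the following facts from \cite{BN1,BN2}; see also \cite{BM}.
\begin{itemize}
\item[(D1)] Maps in $W^{s,p}(\S^n,\S^n)$, $sp=n$, belong to VMO and so have a degree, which extends the Brouwer degree. Smooth maps are dense in $W^{s,p}(\S^n,\S^n)$, and the degree is locally constant there.
\item[(D2)] Let $n=1$ and $\S^1\subset\C$. Then $\deg(u\bar v)=\deg u-\deg v$. If $E_2(u)<\infty$, then $\deg u=\sum_j j|\hat u_j|^2$.
\item[(D3)] Let $P$ be the orthogonal projection of $L^2(\S^1)$ onto the Hardy space $H^2$. For $u\in\mathrm{VMO}(\S^1,\S^1)$ the Toeplitz operator $T_{\bar u}:f\mapsto P(\bar uf)$ on $H^2$ is Fredholm of index $\deg u$.
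\end{itemize}

\subsection{Balancing}
The group $\Mob$ is generated by $O(n+1)$ and the orientation preserving maps
\[
\phi_z(x):=z+\frac{1-|z|^2}{|x+z|^2}\,(x+z),\qquad z\in\R^{n+1},\ |z|<1 .
\]
Every $\phi\in\Mob$ satisfies $|\phi(x)-\phi(y)|^2=|\phi'(x)|\,|\phi'(y)|\,|x-y|^2$. Hence the measure $|x-y|^{-2n}dx\,dy$ is invariant, and $E_p(u\circ\phi)=E_p(u)$. As $z\to\xi\in\S^n$, the maps $\phi_z$ converge to the constant $\xi$, locally uniformly on $\S^n\setminus\{-\xi\}$.

\begin{lemma}\label{la:balance}
If $u\in W^{s,p}(\S^n,\S^n)$ and $\deg u\neq0$, then $u\circ\phi_z$ is balanced for some $z$.
\end{lemma}

\begin{proof}
If $u$ is smooth, $z\mapsto\int u\circ\phi_z$ is a continuous extension of $u$ to the closed ball. It has a zero because $\deg u\ne0$.

In general, take smooth maps $u_k\to u$ of the same degree and points $z_k$ such that $v_k:=u_k\circ\phi_{z_k}$ is balanced. We may assume that $z_k\to z$. If $|z|<1$, then $u\circ\phi_z$ is balanced. Suppose that $|z|=1$, and let $K\subset\S^n\setminus\{-z\}$ be compact. Then
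\[
\int_K\int_K|v_k(x)-v_k(y)|^p\le 4^n\int_{\phi_{z_k}(K)}\int_{\phi_{z_k}(K)}\frac{|u_k(x)-u_k(y)|^p}{|x-y|^{2n}}\longrightarrow0,
\]
because the last integrands converge in $L^1(\S^n\times\S^n)$ and the sets $\phi_{z_k}(K)$ shrink to a point. As $K$ is arbitrary and $|v_k|=1$, we get $\iint|v_k(x)-v_k(y)|^2\to0$. But this integral equals $2$ for a balanced map.
\end{proof}

\subsection{Spherical harmonics}
Let $P_\ell$ be the Gegenbauer polynomial of degree $\ell$ for $\S^n$, normalized by $P_\ell(1)=1$. Thus $P_1(t)=t$ and $|P_\ell|\le1$ on $[-1,1]$. For $n=1$ we have $P_\ell(\cos\theta)=\cos\ell\theta$. If $(e_{\ell,j})_{j\le N_\ell}$ is a real orthonormal basis of the spherical harmonics of degree $\ell$, then $N_\ell=O(\ell^{n-1})$ and
\begin{equation}\label{eq:addition}
N_\ell\,P_\ell(x\cdot y)=\sum_{j}e_{\ell,j}(x)\,e_{\ell,j}(y).
\end{equation}
By the Funk--Hecke formula, a bounded kernel $K(x\cdot y)$ acts on these harmonics as multiplication by $\int K(x\cdot y)P_\ell(x\cdot y)\,dy$.

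We need these eigenvalues for powers of the distance. Write $(c)_\ell=c(c+1)\cdots(c+\ell-1)$. For $b>-\frac n2$, Appendix~\ref{a:kappa} shows that
\begin{equation}\label{eq:kappa}
\kappa_\ell(b):=\int_{\S^n}X^bP_\ell(x\cdot y)\,dy
=\frac{4^b\,\Gamma(n)\,\Gamma(b+\frac n2)}{\Gamma(\frac n2)}\,\frac{(-b)_\ell}{\Gamma(b+n+\ell)} .
\end{equation}
In particular $E_p(\id)=\kappa_0(a)$, which is the value in \eqref{eq:sharp}. Also $\kappa_\ell(b)=O(\ell^{-2b-n})$. So for $b>0$ the expansion
\begin{equation}\label{eq:expansion}
|\xi-\eta|^{2b}=\sum_{\ell\ge0}\kappa_\ell(b)\,N_\ell\,P_\ell(\xi\cdot\eta),\qquad \xi,\eta\in\S^n,
\end{equation}
converges absolutely and uniformly.

\section{The Main Lemma}\label{s:main}

\begin{lemma}\label{la:main}
Let $\max\{2,n\}<p\le2n+4$, and let $u\in W^{s,p}(\S^n,\S^n)$ be balanced. Then there is $O\in O(n+1)$ such that
\[
E_p(u)-E_p(\id)\ \ageq\ \|u-O\|^2+E_p(u-O).
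\]
\end{lemma}

Here a matrix is identified with the linear map that it induces on $\S^n$.

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $p>2$. By Lemma~\ref{la:balance} we can apply Lemma~\ref{la:main} to $u\circ\phi_z$. Since
\[
E_p(u\circ\phi_z-O)=E_p(u-O\circ\phi_z^{-1}),
\]
we obtain \eqref{eq:sharp} and \eqref{eq:stab}. Equality in \eqref{eq:sharp} forces $u=O\circ\phi_z^{-1}$. Conversely, all M\"obius maps have the energy of the identity.

If $p\le2$, then $n=1$. The claim is then contained in Theorem~\ref{th:alldegrees}, whose proof does not use this section.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{la:main}]
Set $\delta:=E_p(u)-E_p(\id)$.

\emph{Step 1. We show that}
\begin{equation}\label{eq:step1}
\delta\ \ageq\ \iint(Y-X)^2 .
\end{equation}
Let $r:=\max\{1,a\}$. Then $r<q$, because $q>1$ and $a<q$. For $T\ge0$ put
\[
\psi(T):=T^q-1-\frac qr\,(T^r-1).
\]
We have $\psi(1)=0$ and $\psi'(T)=q(T^{q-1}-T^{r-1})$, so $\psi>0$ away from $T=1$. Moreover $\psi''(1)=q(q-r)>0$, and $\psi(T)\sim T^q$ as $T\to\infty$. Therefore
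\begin{equation}\label{eq:psi}
\psi(T)\ageq(\sqrt T-1)^2,\qquad\text{and}\qquad \psi(T)\ageq(T-1)^2\ \text{ if }q\ge2 .
\end{equation}
Taking $T=Y/X$ we find
\[
\delta=\iint\psi\Big(\frac YX\Big)X^a+\frac qr\iint\big(Y^rX^{a-r}-X^a\big).
\]
All integrals are finite, since $T^r\le1+T^q$. The last integral is nonnegative by Lemma~\ref{la:domain} if $a\le1$, and by Lemma~\ref{la:target} if $1<a\le2$.

For the first integral recall that $X,Y\le4$. If $a\le1$, then $X^a\ageq X$, and \eqref{eq:psi} gives
\[
\psi(Y/X)\,X^a\ageq(\sqrt Y-\sqrt X)^2\ageq(Y-X)^2 .
\]
If $1<a\le2$, then $q>2$ and $X^a\ageq X^2$, and the second part of \eqref{eq:psi} gives the same bound. This proves \eqref{eq:step1}.

\emph{Step 2. We find $O\in O(n+1)$ with $\|u-O\|^2\aleq\delta$.}
Let $M:=\int u(x)\otimes x\,dx$ and $A:=(n+1)M$. Then $A$ is the orthogonal projection of $u$ onto the linear maps. With $|\cdot|$ the Frobenius norm,
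\[
\|u-A\|^2=1-(n+1)|M|^2 .
\]
The matrix $\int u\otimes u$ has trace one, so its squared norm is at least $\frac1{n+1}$. Hence
\begin{align*}
\frac14\iint(Y-X)^2&=\iint\big(u(x)\cdot u(y)-x\cdot y\big)^2\\
&=\Big|\int u\otimes u\Big|^2-2|M|^2+\frac1{n+1}\ \ge\ \frac2{n+1}\|u-A\|^2 .
\end{align*}
By Step 1, $\|u-A\|^2\aleq\delta$.

Write $A=OS$ with $O$ orthogonal and $S$ symmetric and positive semidefinite. Since $|A|^2\le n+1$,
\[
|x\cdot(S^2-I)x|=\big||Ax|^2-|u(x)|^2\big|\aleq|Ax-u(x)| .
\]
The $L^2(\S^n)$-norm of the associated quadratic form is a norm on symmetric matrices. So $|S-I|\le|S^2-I|\aleq\|u-A\|$, and $\|u-O\|^2\aleq\delta$ follows.

\emph{Step 3. We show that $E_p(u-O)\aleq\delta$.}
Replacing $u$ by $O^{T}u$, we may assume that $O=I$. Put $w(x):=u(x)-x$. From $|u|=1$ we get $2\,x\cdot w=-|w|^2$. For $p\ge2$ there is $c_p>0$ such that
\[
|\xi+\eta|^p\ge|\xi|^p+p|\xi|^{p-2}\xi\cdot\eta+c_p|\eta|^p\qquad\text{for all }\xi,\eta\in\R^{n+1}.
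\]
With $\xi=x-y$ and $\eta=w(x)-w(y)$ this yields
\begin{equation}\label{eq:convex}
\delta\ \ge\ p\iint X^{a-1}(x-y)\cdot(w(x)-w(y))+c_pE_p(w).
\end{equation}
The integral converges absolutely by H\"older's inequality. For a bounded kernel $K=K(x\cdot y)$, rotational symmetry gives $\int K\,(x-y)\,dy=\frac12\big(\int KX\,dy\big)x$, and hence
\[
\iint K\,(x-y)\cdot(w(x)-w(y))=\Big(\iint KX\Big)\int x\cdot w .
\]
Take $K=\min\{X^{a-1},j\}$ and let $j\to\infty$. The integral in \eqref{eq:convex} turns out to be $-\frac12E_p(\id)\|w\|^2$. Thus $E_p(w)\aleq\delta+\|w\|^2\aleq\delta$ by Step 2.
\end{proof}

\section{Estimates for balanced maps}\label{s:balanced}

We now prove \eqref{eq:goal}. In this section $u:\S^n\to\S^n$ is any measurable balanced map.

\subsection{Expansion on the domain}

\begin{lemma}\label{la:domain}
If $-\frac n2<a\le1$, then $\iint YX^{a-1}\ge\iint X^a$.
\end{lemma}

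\begin{proof}
Let $b:=a-1\in(-\frac n2-1,0]$, and let $u=\sum_\ell u_\ell$ be the expansion in spherical harmonics. Apply the Funk--Hecke formula to the kernels $\min\{X^b,j\}$ and let $j\to\infty$. By monotone convergence,
\begin{equation}\label{eq:quadratic}
\iint YX^b=2\sum_{\ell\ge1}\lambda_\ell\|u_\ell\|^2,\qquad \lambda_\ell:=\int_{\S^n}\big(1-P_\ell(x\cdot y)\big)X^b\,dy .
\end{equation}
Since $1-P_\ell(x\cdot y)=O(X)$, each $\lambda_\ell$ is finite and depends holomorphically on $b$ for $\operatorname{Re}b>-\frac n2-1$. For $b>-\frac n2$ we compute from \eqref{eq:kappa} that
\[
\lambda_{\ell+1}-\lambda_\ell=\kappa_\ell(b)-\kappa_{\ell+1}(b)
=\frac{2\cdot4^b\,\Gamma(n)\,\Gamma(b+\frac n2+1)}{\Gamma(\frac n2)}\,\frac{(-b)_\ell}{\Gamma(b+n+\ell+1)} .
\]
By analytic continuation the outer terms agree for all $b>-\frac n2-1$. The right-hand side is nonnegative when $b\le0$. So $\lambda_\ell\ge\lambda_1$ for all $\ell\ge1$.

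As $u$ is balanced, $\sum_{\ell\ge1}\|u_\ell\|^2=\|u\|^2=1$. Thus \eqref{eq:quadratic} is at least $2\lambda_1=\iint X^{b+1}$.
\end{proof}

\subsection{Expansion on the target}

\begin{lemma}\label{la:target}
If $1\le a\le2$, then $\iint Y^a\ge\iint X^a$.
\end{lemma}

\begin{proof}
Insert $\xi=u(x)$ and $\eta=u(y)$ in \eqref{eq:expansion}, and use \eqref{eq:addition}:
\[
\iint Y^a=\kappa_0(a)+\sum_{\ell\ge1}\kappa_\ell(a)\sum_j\Big(\int e_{\ell,j}\circ u\Big)^2 .
\]
The term with $\ell=1$ vanishes because $u$ is balanced. For $\ell\ge2$ the product
\[
(-a)_\ell=(-a)(1-a)(2-a)\cdots(\ell-1-a)
\]
is nonnegative, and therefore so is $\kappa_\ell(a)$. Finally, $\kappa_0(a)=\iint X^a$.
\end{proof}

\section{Higher degrees on the circle: Proof of Theorem~\ref{th:alldegrees}}\label{s:circle}

Now $n=1$ and $\S^1\subset\C$. The case $d=0$ is trivial, and after conjugating we may assume that $d=\deg u\ge1$.

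Let $P_-:=1-P$, and let $H_u:=P_-uP$ be the Hankel operator of $u$. Its Hilbert--Schmidt norm is given by $\|H_u\|_{HS}^2=\sum_{j<0}|j||\hat u_j|^2$. Since $E_2(u)=\sum_j|j||\hat u_j|^2$, fact (D2) gives
\begin{equation}\label{eq:E2}
E_2(u^k)=kd+2\|H_{u^k}\|_{HS}^2\qquad\text{for }k\ge1,\text{ if }E_2(u)<\infty .
\end{equation}

\begin{lemma}\label{la:Fk}
For $k\ge2$ and $\zeta\in\S^1$ let $F_k(\zeta):=k^2|1-\zeta|^2-|1-\zeta^k|^2$. If $E_4(u)<\infty$, then
\[
I_k(u):=\iint\frac{F_k\big(u(x)\overline{u(y)}\big)}{|x-y|^2}\ \ge\ (k^2-k)\,d .
\]
\end{lemma}

\begin{proof}
We have $0\le F_k(\zeta)\le C_k|1-\zeta|^4$. By dominated convergence $I_k$ is continuous on $W^{1/4,4}(\S^1,\S^1)$, so by (D1) we may assume that $u$ is smooth. For unimodular $u$ and $v$ the identity
\[
H_{uv}=H_u\,(PvP)+(P_-uP_-)\,H_v
\]
shows that $\|H_{uv}\|_{HS}\le\|H_u\|_{HS}+\|H_v\|_{HS}$. Hence $\|H_{u^k}\|_{HS}\le k\|H_u\|_{HS}$. By \eqref{eq:E2},
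\[
I_k(u)=k^2E_2(u)-E_2(u^k)\ge(k^2-k)\,d .\qedhere
\]
\end{proof}

Note that $F_2(\zeta)=|1-\zeta|^4$, so $I_2=E_4$. The next lemma treats the case of equality for $k=2$.

\begin{lemma}\label{la:equality}
If $E_4(u)=2d$, then $H_u=0$.
\end{lemma}

\begin{proof}
Consider the double commutator
\[
\mathcal A:=uP\bar u-2P+\bar uPu\qquad\text{on }L^2(\S^1).
\]
The projection $P$ is the strong limit, as $\rho\uparrow1$, of the operators with kernels $(1-\rho x\bar y)^{-1}$. These kernels are bounded by $2|x-y|^{-1}$. So $\mathcal A$ has the kernel $-|u(x)-u(y)|^2(1-x\bar y)^{-1}$, and $\|\mathcal A\|_{HS}^2=E_4(u)$.

By (D3) the kernel of $T_{\bar u}$ has dimension at least $d$. It contains an outer function. Indeed, if $f=\theta g$ with $\theta$ inner and $P(\bar uf)=0$, then $\bar ug=\bar\theta\,\bar uf$ is also orthogonal to $H^2$. Choose orthonormal $f_1,\dots,f_d\in\ker T_{\bar u}$ with $f_1$ outer, and put $g_j:=\bar uf_j$. Then $Pf_j=f_j$ and $Pg_j=0$, so these $2d$ functions are orthonormal. We compute
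\[
\langle\mathcal Af_j,f_j\rangle=-1-\|P_-(uf_j)\|^2,\qquad
\langle\mathcal Ag_j,g_j\rangle=1+\|P(\bar u^2f_j)\|^2 .
\]
The sum of the squares of these $2d$ numbers is at most $\|\mathcal A\|_{HS}^2=2d$. Hence $uf_1\in H^2$. The polynomial multiples of $f_1$ are dense in $H^2$, and so $uH^2\subset H^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:alldegrees}]
Let $\kappa_k:=\kappa_k(q)$. The expansion \eqref{eq:expansion} vanishes on the diagonal, so it can be written as
\begin{equation}\label{eq:series}
|1-\zeta|^p=-\sum_{k\ge1}\kappa_k\,|1-\zeta^k|^2,\qquad\zeta\in\S^1 .
\end{equation}

Let $1<p\le2$. Then $E_2(u)\aleq E_p(u)<\infty$. By \eqref{eq:kappa}, $\kappa_1<0$ and $\kappa_k\le0$ for all $k\ge1$. Monotone convergence and \eqref{eq:E2} give
\[
E_p(u)=\sum_{k\ge1}|\kappa_k|\,E_2(u^k)\ \ge\ d\sum_{k\ge1}|\kappa_k|\,k=d\,E_p(\id).
\]
Equality implies $H_u=0$.

Let $2<p\le4$. Then $E_4(u)\aleq E_p(u)<\infty$. Now $\kappa_2>0$ and $\kappa_k\ge0$ for all $k\ge2$, and $\sum k^2|\kappa_k|<\infty$. Dividing \eqref{eq:series} by $|1-\zeta|^2$ and letting $\zeta\to1$, we see that $\sum_{k\ge1}k^2\kappa_k=0$. Therefore
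\[
|1-\zeta|^p=\sum_{k\ge2}\kappa_kF_k(\zeta),
\]
a series of nonnegative terms. By Lemma~\ref{la:Fk},
\[
E_p(u)=\sum_{k\ge2}\kappa_kI_k(u)\ \ge\ d\sum_{k\ge2}\kappa_k(k^2-k)=d\,E_p(\id).
\]
Equality implies $E_4(u)=2d$, and so $H_u=0$ by Lemma~\ref{la:equality}.

In both cases equality forces $u$ to be an inner function. Then $T_{\bar u}$ is onto with kernel $H^2\ominus uH^2$, which has dimension $d$ by (D3). So $u$ is a Blaschke product of degree $d$. Conversely, such a product has $E_2(u^k)=kd$ for all $k$, and both displayed inequalities become equalities.
\end{proof}

\section{Existence for small $s$: Proof of Theorem~\ref{th:existence}}\label{s:existence}

We keep $n=1$. For $p\le6$ the infimum is attained by Theorem~\ref{th:main}. From now on let $p\ge6$.

\subsection{A lower bound}

\begin{lemma}\label{la:lower}
If $u\in W^{s,p}(\S^1,\S^1)$ is balanced or has nonzero degree, then $E_p(u)\ge\frac29\,3^q$.
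\end{lemma}

\begin{proof}
By Lemma~\ref{la:balance} we may assume that $u$ is balanced. Then $\frac12Y\,dx\,dy$ is a probability measure, and $\iint Y^2\ge\iint X^2=6$ by Lemma~\ref{la:target}. Let $r:=\frac p3\ge2$. Jensen's inequality gives
\[
\frac12\iint Y^r\ \ge\ \Big(\frac12\iint Y^2\Big)^{r-1}\ \ge\ 3^{r-1}.
\]
On the other hand, by H\"older's inequality,
\[
\iint Y^r=\iint\Big(\frac{Y^q}{X}\Big)^{2/3}X^{2/3}\ \le\ E_p(u)^{2/3}\,6^{1/3}.
\]
Hence $E_p(u)\ge(\frac23)^{3/2}\,6^{-1/2}\,3^q=\frac29\,3^q$.
\end{proof}

\subsection{A competitor}

\begin{lemma}\label{la:upper}
There is a Lipschitz map $v:\S^1\to\S^1$ of degree one with $E_p(v)<\frac5{12}\,3^q$.
\end{lemma}

\begin{proof}
Identify the domain with $\R\cup\{\infty\}$ by an orientation preserving M\"obius map. Then
\[
4\pi^2E_p(v)=\int_\R\int_\R\frac{|v(x)-v(y)|^p}{(x-y)^2}\,dx\,dy .
\]
The M\"obius map $\tau(x)=\frac1{1-x}$ has order three. It permutes the arcs $\mathcal I_0=(0,1)$, $\mathcal I_1=(1,\infty)$ and $\mathcal I_2=(-\infty,0)$ cyclically. We parametrize $\mathcal I_j$ by
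\[
x_j(\alpha):=\tau^j\Big(\frac{e^\alpha}{1+e^\alpha}\Big),\qquad\alpha\in\R .
\]
Put
\[
\eps:=\frac2{\sqrt3\,p},\qquad L:=\frac\pi{3\eps},\qquad [\alpha]:=\max\{-L,\min\{\alpha,L\}\},
\]
and define
\[
v(x_j(\alpha)):=\exp\Big(i\Big(\frac{2\pi j}3+\eps[\alpha]\Big)\Big).
\]
This map is constant near each of the points $0$, $1$ and $\infty$. It is Lipschitz on the circle and has degree one. Since $v\circ\tau=e^{2\pi i/3}v$,
\[
4\pi^2E_p(v)=3J_0+6J_1,\qquad J_k:=\int_{\mathcal I_0}\int_{\mathcal I_k}\frac{|v(x)-v(y)|^p}{(x-y)^2}\,dy\,dx .
\]
As $p\ge6$, we have $\eps^2\le\frac1{27}$ and $L\ge\sqrt3\,\pi$.

\emph{Estimate of $J_1$.} Let $x=x_0(\alpha)$, $y=x_1(\beta)$, $\xi=e^\alpha$ and $\eta=e^\beta$. Then $x=\frac\xi{1+\xi}$ and $y=1+\eta$, so
\[
\frac{dx\,dy}{(x-y)^2}=\frac{d\xi\,d\eta}{(1+\eta+\xi\eta)^2}.
\]
The angle from $v(x)$ to $v(y)$ is $t=\frac{2\pi}3+\eps([\beta]-[\alpha])\in[0,\frac{4\pi}3]$. The function $\log(2\sin\frac t2)$ is concave and has slope $\frac1{2\sqrt3}$ at $t=\frac{2\pi}3$. By the choice of $\eps$,
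\[
|v(x)-v(y)|^p\le3^q\,e^{([\beta]-[\alpha])/3}.
\]
We estimate the contributions of four regions to $3^{-q}J_1$.

Where $\alpha\le L$ and $\beta\ge-L$, we have $[\beta]-[\alpha]\le\beta-\alpha$. The contribution is at most
\[
\int_0^\infty\!\!\int_0^\infty\frac{\xi^{-1/3}\eta^{1/3}\,d\xi\,d\eta}{(1+\eta(1+\xi))^2}
=B\big(\tfrac43,\tfrac23\big)\,B\big(\tfrac23,\tfrac23\big)=\Gamma\big(\tfrac23\big)^3<2.5 .
\]
Where $\alpha>L$ and $\beta<-L$, we have $v(x)=v(y)$. Where $\alpha>L$ and $\beta\ge-L$, the contribution is at most
\[
e^{-L/3}\int_{e^{-L}}^\infty\int_{e^L}^\infty\frac{\eta^{1/3}}{(\xi\eta)^2}\,d\xi\,d\eta=\tfrac32\,e^{-2L/3}.
\]
Where $\alpha\le L$ and $\beta<-L$, it is at most
\[
e^{-L/3}\int_0^{e^{-L}}\!\!\int_0^{e^L}\xi^{-1/3}\,d\xi\,d\eta=\tfrac32\,e^{-2L/3}.
\]
Since $3e^{-2\pi/\sqrt3}<0.1$, we obtain $J_1<2.6\cdot3^q$.

\emph{Estimate of $J_0$.} For $x=x_0(\alpha)$, $y=x_0(\beta)$ and $\rho=|\alpha-\beta|$, the measure is $d\alpha\,d\beta/(4\sinh^2\frac\rho2)$. We have
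\[
|v(x)-v(y)|\le\min\big\{\sqrt3,\ \eps\,|[\alpha]-[\beta]|\big\},
\]
and hence
\[
|v(x)-v(y)|^p\le3^{q-3/2}\,\eps^3\rho^2\,|[\alpha]-[\beta]| .
\]
Moreover $\int_\R([\alpha+\rho]-[\alpha])\,d\alpha=2L\rho$. Therefore
\[
J_0\le3^{q-3/2}\cdot4L\eps^3\int_0^\infty\frac{\rho^3\,d\rho}{4\sinh^2\frac\rho2}
=3^{q-3/2}\cdot8\pi\,\zeta(3)\,\eps^2<0.22\cdot3^q .
\]

Altogether $4\pi^2E_p(v)<16.3\cdot3^q$, and $16.3<\frac5{12}\cdot4\pi^2$.
\end{proof}

\subsection{Compactness}

\begin{proof}[Proof of Theorem~\ref{th:existence}]
The two lemmas give \eqref{eq:twosided}. Let $(u_k)$ be a minimizing sequence of degree one. By Lemma~\ref{la:balance} we may assume that every $u_k$ is balanced. The embedding of $W^{s,p}(\S^1)$ in $L^1$ is compact, so a subsequence converges almost everywhere to a map $u$. This map takes values in $\S^1$ and is balanced, and $E_p(u)\le m_p(1)$ by Fatou's lemma. It remains to show that $\deg u=1$.

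Suppose not, and put $v_k:=u_k\bar u\in W^{s,p}(\S^1,\S^1)$. Then $v_k\to1$ almost everywhere, and $\deg v_k=1-\deg u\neq0$ by (D2). In the space $L^p(|x-y|^{-2}dx\,dy)$ consider
\[
f_k:=u_k(x)-u_k(y),\qquad f:=u(x)-u(y).
\]
The sequence $f_k$ is bounded and converges to $f$ almost everywhere. By the Brezis--Lieb lemma \cite{BL},
\[
\|f_k\|_{L^p}^p=\|f\|_{L^p}^p+\|f_k-f\|_{L^p}^p+o(1).
\]
Now
\[
f_k-f=(v_k(x)-1)\,f+u(y)\,(v_k(x)-v_k(y)),
\]
and the first summand tends to zero in $L^p$ by dominated convergence. Thus
\[
E_p(u_k)=E_p(u)+E_p(v_k)+o(1).
\]
Lemma~\ref{la:lower} applies to $u$, which is balanced, and to $v_k$, which has nonzero degree. So $m_p(1)\ge\frac49\,3^q$. Since $\frac49>\frac5{12}$, this contradicts Lemma~\ref{la:upper}.
\end{proof}

\appendix

\section{The eigenvalues of powers of the distance}\label{a:kappa}

Formula \eqref{eq:kappa} is classical; we include its short proof. For fixed $x$, the variable $t=X/4\in(0,1)$ has the density $(t(1-t))^{\frac n2-1}/B(\frac n2,\frac n2)$, and $x\cdot y=1-2t$. Rodrigues' formula reads
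\[
(t(1-t))^{\frac n2-1}P_\ell(1-2t)=\frac1{(\frac n2)_\ell}\,\frac{d^\ell}{dt^\ell}\,(t(1-t))^{\ell+\frac n2-1}.
\]
Multiply by $(4t)^b$ and integrate by parts $\ell$ times. The boundary terms vanish because $b>-\frac n2$. We get
\[
\kappa_\ell(b)=4^b\,\frac{(-b)_\ell}{(\frac n2)_\ell}\,\frac{B(b+\frac n2,\ell+\frac n2)}{B(\frac n2,\frac n2)},
\]
which is \eqref{eq:kappa}.

\section{The identity is not minimal for small $s$}\label{a:notmin}

\begin{proof}[Proof of Proposition~\ref{pr:notmin}]
Let $g$ be an orientation preserving diffeomorphism of $\S^n$ with Jacobian $J$. A change of variables gives
\[
E_p(g^{-1})=\iint|x-y|^{p-2n}\,\Theta(x,y),\qquad
\Theta(x,y):=J(x)J(y)\,\frac{|x-y|^{2n}}{|g(x)-g(y)|^{2n}} .
\]
The function $\Theta$ is bounded, and continuous off the diagonal. As $p\to\infty$, the weight $|x-y|^{p-2n}$ concentrates on the pairs $(x,-x)$. Therefore
\[
\lim_{p\to\infty}\frac{E_p(g^{-1})}{E_p(\id)}=\int\Theta(x,-x)\,dx .
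\]
It suffices to find $g$ for which this is less than one.

Let $h\ne0$ be a spherical harmonic of degree three, and let $V$ be its gradient on $\S^n$. Then $V(-x)=V(x)$. For small $t>0$ put
\[
g(x):=\frac{x+tV(x)}{|x+tV(x)|}.
\]
We have $|g(x)-g(-x)|^2=4/(1+t^2|V(x)|^2)$. Also $\int J=1$ and $J=1+t\,\Delta h+O(t^2)$, where $\Delta h=-3(n+2)h$ is odd. Hence
\[
\int J(x)J(-x)\,dx=1+\int(J(x)-1)(J(-x)-1)\,dx=1-t^2\|\Delta h\|^2+O(t^3).
\]
Since $\|\Delta h\|^2=3(n+2)\|V\|^2$, we conclude that
\[
\int\Theta(x,-x)\,dx=1-(2n+6)\,t^2\|V\|^2+O(t^3),
\]
which is less than one for small $t$.
\end{proof}

\end{document}
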